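# Topological Bounds for the Moduli Space of Complete Embedded Constant Mean Curvature Surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study complete embedded, or Alexandrov embedded, surfaces in $\mathbb R^3$ with nonzero constant mean curvature, genus $g$ and $k$ ends. Kusner, Mazzeo and Pollack proved that their moduli space is locally a real analytic variety of finite dimension, and computed the dimension where the Jacobi operator has no $L^2$-nullspace. With no hypothesis on the Jacobi operator, we prove that the dimension and the $L^2$-nullity are at most $C(g+k)$, where $C$ is universal. Locally, a surface is determined by $C(g+k)$ derivatives at any one of its points. Globally, it is determined by its conformal type, its Hopf differential and as many derivatives of its metric at one point. These results follow from an inequality for Jacobi fields: the sum of the decay rates at the ends and the vanishing order at a point is at most $C(g+k)$. The linear growth in $k$ is optimal.

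## I. Introduction

Complete embedded surfaces of constant mean curvature come in finite dimensional families. The dimension is known at surfaces where the linearized problem is unobstructed. Our purpose is to control the moduli space at every surface, in terms of the topology alone.

A *CMC surface* will mean a connected surface $\Sigma$ of finite topology, immersed in $\mathbb R^3$ so that the principal curvatures have sum $2$, and *Alexandrov embedded*. The last condition means that $\Sigma=\partial\Omega$, that the immersion extends to a proper immersion $F:\Omega\to\mathbb R^3$ of the three-manifold $\Omega$, and that the mean curvature vector points into $\Omega$. After a dilation, every properly embedded surface of finite topology and nonzero constant mean curvature is of this kind.

Meeks [21] showed that such a surface cannot have exactly one end. Korevaar, Kusner and Solomon [18] showed that each end converges to an embedded Delaunay surface, and that the Delaunay surfaces are the only examples with two ends. Kapouleas [15] constructed examples of every genus. We assume throughout that there are $k\ge3$ ends. Let $\widehat{\mathcal M}_{g,k}$ be the space of CMC surfaces of genus $g$ with $k$ ends, and $\mathcal M_{g,k}$ its quotient by the Euclidean group.

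Deformations of $\Sigma$ are governed by the Jacobi operator
$$
L=\Delta_\Sigma+|\mathbf A|^2, \tag{1.1}
$$
where $\mathbf A$ is the second fundamental form. Solutions of $Lu=0$ are called Jacobi fields. Let $\mathcal J(\Sigma)$ be the space of those with subexponential growth, and $\mathcal N(\Sigma)$ the subspace of those in $L^2$. One calls $\Sigma$ *nondegenerate* if $\mathcal N(\Sigma)=0$.

The main theorem of Kusner, Mazzeo and Pollack [19] says that $\mathcal M_{g,k}$ is locally a finite dimensional real analytic variety, and is an orbifold of dimension $3k-6$ near a nondegenerate surface. At other surfaces the finiteness comes from Fredholm theory and carries no bound. Later work treats genus zero surfaces with coplanar ends, which were classified in [14]. For these, Korevaar, Kusner and Ratzkin [17] proved $\dim\mathcal N\le k-2$, and with Grosse-Brauckmann and Sullivan [13] they proved $\mathcal N=0$. Both arguments use a mirror symmetry. We know of no earlier topological bound on $\dim\mathcal N$, or on $\dim\mathcal M_{g,k}$, that holds in general.

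Given $p\in\Sigma$, a holomorphic coordinate $z$ centered at $p$, and a smooth real function $\phi$ near $p$, put
$$
j_N\phi=\big(\phi(p),\ \partial_z\phi(p),\ \dots,\ \partial_z^N\phi(p)\big)\in\mathbb R\times\mathbb C^N=\mathbb R^{2N+1}. \tag{1.2}
$$
Our main result is the following.

**Theorem 1.3.** *There is a universal integer $C_0$ such that the following hold with $N=C_0(g+k)$, for every $\Sigma\in\widehat{\mathcal M}_{g,k}$ and every $p\in\Sigma$.*

*(a) The map $j_N$ is injective on $\mathcal J(\Sigma)$. Consequently*
$$
3k+\dim\mathcal N(\Sigma)\le 2N+1\qquad\text{and}\qquad \dim\mathcal M_{g,k}\le 2N-5 .
$$

*(b) Write each surface close to $\Sigma$, near $p$, as the normal graph of a function $\phi$. Then $j_N\phi$ embeds a neighborhood of $\Sigma$ in $\widehat{\mathcal M}_{g,k}$ as a real analytic subvariety of an open set in $\mathbb R^{2N+1}$.*

*(c) Suppose that two CMC surfaces are conformally parametrized by the Riemann surface $\Sigma$, with metrics $U_1^2|dz|^2$ and $U_2^2|dz|^2$ and with the same Hopf differential. If $j_N\log U_1=j_N\log U_2$, they are congruent.*

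The two surfaces in (c) are not assumed to be close.

All three statements come from one inequality. Conformally, $\Sigma$ is a closed Riemann surface $\overline\Sigma$ with $k$ punctures. For $p\in\overline\Sigma$ and a holomorphic coordinate $\zeta$ centered at $p$, define
$$
\operatorname{ord}_pu=\sup\{\gamma\in\mathbb R:\ u=O(|\zeta|^\gamma)\text{ as }\zeta\to0\}. \tag{1.4}
$$
At a point of $\Sigma$ this is the vanishing order. At a puncture it is the exponential decay rate in the variable $t=-\log|\zeta|$, and it is negative for exponentially growing functions.

**Theorem 1.5.** *There is a universal constant $C_1$ with the following property. Let $\Sigma\in\widehat{\mathcal M}_{g,k}$, and let $S\subset\overline\Sigma$ be a finite set containing the punctures. Every nonzero Jacobi field $u$ of at most exponential growth satisfies*
$$
\sum_{p\in S}\operatorname{ord}_pu\le C_1\,(g+|S|).
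$$

The two theorems are proved in §V, from Propositions 3.7 and 4.1.

**Remark 1.6.** Theorem 1.5 shows that a weighted form of the nondegeneracy hypothesis of [19] always holds. A field in $\mathcal J(\Sigma)$ vanishes if its decay rate on a single end exceeds $C_1(g+k)$. It also vanishes if its decay rate on every end exceeds $C_1(1+g/k)$. In genus zero the second threshold is independent of $k$.

**Remark 1.7.** The linear dependence on $k$ cannot be improved. For Theorem 1.3(a) this is clear, since $\dim\mathcal J\ge3k$. For Theorem 1.5, take one of Grosse-Brauckmann's genus zero surfaces with $k$ ends and $k$-fold dihedral symmetry [12]. Rotation about its axis gives a nonzero Jacobi field of at most linear growth. This field is invariant under the rotation of order $k$ and vanishes at a fixed point of that rotation, so it vanishes there to order at least $k$.

**Remark 1.8.** One would like to know that $\dim\mathcal M_{g,k}=3k-6$ at every point, and that all genus zero surfaces are nondegenerate. We prove neither statement, and we do not know whether the genus is needed in our bounds. The constants come from compactness arguments and are not computed.

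The nullity of a compact minimal or CMC surface is bounded linearly in terms of its genus and area; see Ejiri–Micallef [11] and Seemungal–Sharp [24]. The estimates of Donnelly–Fefferman [10] and Dong [9] for vanishing orders also depend on the geometry of a compact surface. Here the area is infinite, and even after the ends are removed the surface may contain arbitrarily long, nearly pinched necks. The main point is to get estimates independent of these necks.

In §III we show that outside $C(g+k)$ conformal cylinders, on which the potential of $L$ is uniformly bounded, the integral of $|\mathbf A|^2$ is at most $C(g+k)$. This is a conformal counterpart of the structure theory of Korevaar and Kusner [16]. It uses the two-point inequality for inscribed balls due to Andrews [1], Andrews–Langford–McCoy [2], Brendle [4], [5], [6] and Andrews–Li [3]. In §IV we prove a Carleman estimate in which each cylinder contributes a bounded amount, whatever its length. The spectral gap on the circle plays the role there that it has in the three circles theorem of Colding, De Lellis and Minicozzi [8].

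## II. Background Material

In this section we fix notation, state the results we need from [18] and [19], and derive the inequality for inscribed balls.

Let $\nu$ be the inward unit normal, and write the principal curvatures as $k_1=1+a$ and $k_2=1-a$ with $a\ge0$. In a holomorphic coordinate $z=x+iy$ the metric is $U^2|dz|^2$. Put
$$
W=aU,\qquad P=U^2+W^2 .
$$
We normalize the Hopf differential $q\,dz^2$, which is holomorphic, so that $|q|=UW$ and so that it is positive on the principal direction of $k_1$. With $\Delta=\partial_x^2+\partial_y^2$,
$$
\Delta F=2U^2\nu,\qquad \Delta\nu=-2P\nu,\qquad \Delta\log U=W^2-U^2,\qquad U^2L=\Delta+2P. \tag{2.1}
$$
Away from umbilics, $\Delta\log W=U^2-W^2$.

The metric $P|dz|^2$ is globally defined, and $\nu$ is a harmonic map with $|\nabla\nu|^2=2P$. We shall use the $\varepsilon$-regularity theorem [23]: a harmonic map to $\mathbb S^2$ of sufficiently small energy has $|\nabla\nu|^2$ bounded in the interior by a constant times its energy. On cylinders we write $z=t+i\theta$, with $\theta\in\mathbb S^1=\mathbb R/2\pi\mathbb Z$.

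**Theorem 2.2 [18].** *Each end of a CMC surface converges exponentially, with all derivatives, to an embedded Delaunay surface.*

It follows that $a$ is bounded, and that each end is conformally $[0,\infty)\times\mathbb S^1$ with $U$ lying between two positive constants. Indeed, this is true on a Delaunay surface. The Beltrami coefficient relating the two conformal structures is Hölder continuous at the puncture, so the change of coordinate is a $C^1$ diffeomorphism there.

In particular $t$ is comparable to distance along the end, and $\mathcal J(\Sigma)$ consists of the Jacobi fields of nonnegative order at every puncture. Also $q$ is bounded on the ends, so the Hopf differential has at most double poles. Hence there are at most $4g-4+2k$ umbilics.

**Theorem 2.3 [19].** *For $\Sigma\in\widehat{\mathcal M}_{g,k}$ we have $\dim\mathcal J(\Sigma)=3k+\dim\mathcal N(\Sigma)<\infty$. There are a neighborhood $Y$ of $0$ in $\mathcal J(\Sigma)$ and a real analytic family of surfaces $\Sigma_y$, $y\in Y$, with $\Sigma_0=\Sigma$, whose normal variation at $0$ in the direction $u$ is $u$. A neighborhood of $\Sigma$ in $\widehat{\mathcal M}_{g,k}$ corresponds to the zero set of a real analytic map $Y\to\mathcal N(\Sigma)$.*

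This is Theorem 2.9 and the proof of Theorem 4.1 in [19], together with Remark 1.7 there; see also [20]. Over any prescribed compact set the $\Sigma_y$ may be taken to be normal graphs, depending analytically on $y$ in any prescribed $C^m$ norm. Since $k\ge3$, isotropy groups are finite and $\dim\mathcal M_{g,k}=\dim\widehat{\mathcal M}_{g,k}-6$.

We also need a form of the Ahlfors–Schwarz lemma. If $h$ is continuous on the closed disc $|z|\le R$ and $c\ge0$ is constant, then
$$
\Delta h\ge2(e^h-c)\ \text{ in the viscosity sense}\quad\Longrightarrow\quad e^{h(0)}\le c+12R^{-2}. \tag{2.4}
$$
Indeed, $\eta=12R^2(R^2-|z|^2)^{-2}$ satisfies $\Delta\eta\le2\eta^2$. Thus $\Delta\log(c+\eta)\le2\eta$, and $h-\log(c+\eta)$ cannot have a positive maximum.

### Inscribed Balls

Give $\Omega$ the complete flat metric pulled back by $F$. Let $E(x,\rho)$ be the point at distance $\rho$ along the inward normal geodesic from $x\in\Sigma$. Let $r(x)$ be the largest $\rho$ for which $\operatorname{dist}(E(x,\rho),\Sigma)=\rho$. We use the following standard properties of the cut locus of the boundary.

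* The function $r$ is positive and continuous, and $r\le1/k_1$.
* The map $E$ is injective on $\{\rho<r(x)\}$.
* Let $B(x)$ be the closed ball of radius $r(x)$ about $c(x)=E(x,r(x))$. Its interior misses $\Sigma$, and $F$ maps it isometrically onto a Euclidean ball.
* If $r(x)<1/k_1(x)$, then $B(x)$ touches $\Sigma$ at a second point.

Put $\mu=1/r-1\ge a$. Then $\mu>0$, for otherwise a unit ball would touch $\Sigma$ from inside, and $\Sigma$ would be a sphere by the maximum principle.

**Lemma 2.5.** *The function $h=\log(\mu U^2)$ has the following properties.*

*(i) $\Delta h\ge2(e^h-|q|)\ge0$ in the viscosity sense. Thus $\mathfrak m=\Delta h\,dx\,dy$ is a nonnegative measure on $\Sigma$, independent of the coordinate.*

*(ii) In a coordinate in which $q$ is a positive constant, $\Delta h\ge2\beta\,\partial_x\log\mu-\beta^2$ as distributions, for every $\beta\in\mathbb R$.*

*(iii) $\mathfrak m(\Sigma)\le4\pi|\chi(\Sigma)|$.*

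*Proof.* Let $\phi$ be smooth, with $\phi\ge\mu$ near $x_0$ and equality at $x_0$. Let $e_1,e_2$ be unit principal directions at $x_0$. We claim that at $x_0$
$$
\Delta_\Sigma\log\phi\ \ge\ (e_1\log\phi)^2+2(1-a^2)+2\Big(\phi-\frac{a^2}{\phi}\Big). \tag{2.6}
$$
The computation follows [2], [3], [6]. Put $\kappa=1+\phi$, $D=F(y)-F(x)$ and
$$
Z(x,y)=\tfrac12\kappa(x)|D|^2-\langle D,\nu(x)\rangle .
$$
If $y_0\in B(x_0)\cap\Sigma$, then $Z(x_0,y_0)=0$, and $Z\ge0$ nearby. To see the latter, note that $F$ is injective on a neighborhood of $B(x_0)$, which contains $B(x)$ and $y$. So $Z(x,y)<0$ would put $y$ in the interior of $B(x)$.

Suppose first that $\mu(x_0)>a(x_0)$, and take $y_0\ne x_0$. Reflection in the plane bisecting the chord $D$ takes $\nu(x_0)$ to $\nu(y_0)=\nu(x_0)-\kappa D$. Use normal coordinates along $e_1,e_2$ at $x_0$, and along the reflected frame at $y_0$. The equation $\partial_{x_i}Z=0$ reads $\kappa_i|D|^2=2(\kappa-k_i)\langle D,e_i\rangle$. Using it, we find
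$$
\begin{aligned}
\Delta_xZ&=\tfrac12|D|^2\Big(\Delta_\Sigma\kappa+|\mathbf A|^2\kappa-2\kappa^2-\sum_i\frac{2\kappa_i^2}{\kappa-k_i}\Big)+2\kappa-2,\\
\Delta_yZ&=2\kappa-2,\qquad\qquad \partial_{x_i}\partial_{y_i}Z=-(\kappa-k_i).
\end{aligned}
$$
Since $\sum_i(\partial_{x_i}+\partial_{y_i})^2Z\ge0$, it follows that
$$
\Delta_\Sigma\phi\ge\frac{2\phi_1^2}{\phi-a}+\frac{2\phi_2^2}{\phi+a}+2(1+\phi)(\phi-a^2).
$$
As $2\phi/(\phi-a)\ge2$ and $2\phi/(\phi+a)\ge1$, this gives (2.6).

Suppose next that $\mu(x_0)=a(x_0)$, so that $a(x_0)>0$. Then $\phi$ touches $a$ from above. Hence $\nabla\phi=\nabla a$ and $\Delta_\Sigma\log\phi\ge\Delta_\Sigma\log a=2(1-a^2)$ at $x_0$. Along the geodesic $y(s)$ from $x_0$ in the direction $e_1$,
$$
0\le Z(x_0,y(s))=-\tfrac16(e_1a)s^3+O(s^4).
$$
So $e_1a=0$, and (2.6) holds again.

Multiply (2.6) by $U^2$ and add $2\Delta\log U=2(a^2-1)U^2$. Since $\mu-a^2/\mu\ge\mu-a$, we obtain (i). In the coordinate of (ii) we have $Ue_1=\pm\partial_x$, and $(\partial_x\log\phi)^2\ge2\beta\partial_x\log\phi-\beta^2$. So (ii) holds in the viscosity sense. It is a linear inequality for $h$ with constant coefficients and smooth right side, so it also holds in distributions.

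On each end $q$ is bounded, so $h$ is bounded above by (2.4). Its mean $\bar h(t)$ over circles is convex, hence nonincreasing. Truncate the ends at $t=T$. For almost every $T$, Gauss–Bonnet shows that the truncated surface has $\mathfrak m$-measure $-4\pi\chi(\Sigma)+2\pi\sum\bar h'(T)$, summed over the ends. This gives (iii). $\square$

## III. The Core and the Necks

In this section we replace the metric of $\Sigma$ by a conformal one, consisting of a core of controlled area and a controlled number of flat cylinders. The letter $C$ denotes universal constants.

### Conformal Discs

The first step is a conformal analogue of the radius estimate of Meeks and Tinaglia [22] for embedded discs.

**Proposition 3.1.** *If a holomorphic coordinate maps an open subset of a CMC surface bijectively onto the unit disc, then $U(0)\le C$.*

*Proof.* Suppose not. Maximize $(\frac12-|z|)U$ and rescale the coordinate about the maximum point. This gives CMC surfaces $\Sigma_n=\partial\Omega_n$ containing coordinate discs $|z|<R_n$, with $R_n\to\infty$, on which $U_n\le2$ and $U_n(0)=1$.

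The immersions satisfy $\Delta F_n=\pm2\,\partial_xF_n\times\partial_yF_n$. After translations, a subsequence converges smoothly to a nonconstant weakly conformal solution $f:\mathbb C\to\mathbb R^3$. Its set $\mathcal B$ of branch points is discrete.

The function $\log U_n+|z|^2$ vanishes at $0$, is at most $\log2+|z|^2$, and has Laplacian at least $W_n^2$. By Jensen's formula,
$$
\int_{|z|<R}|q_n|^2\le4\int_{|z|<R}W_n^2\le C(1+R^2)
$$
for each $R$ and large $n$. So a subsequence of $q_n$ converges to an entire function $q$, which must be constant. Lemma 2.5(i) and (2.4), applied on arbitrarily large discs, show that $\mu_nU_n^2\to|q|$ locally uniformly. Thus on $\mathbb C\setminus\mathcal B$ we have, locally uniformly,
$$
\mu_n\to a,\qquad r_n\to r=\frac1{1+a},\qquad F_n\circ c_n\to f+r\nu .
$$
We claim:

**(3.2)** *If $z\ne z'$ are joined by a path in $\mathbb C\setminus\mathcal B$ on which $r$ and $f+r\nu$ are constant, then $f(z)\ne f(z')$.*

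The centers $c_n$ along this path form a path in $\Omega_n$ whose image in $\mathbb R^3$ has diameter $o(1)$. Since $F_n$ is an isometry on $B_n(z)$, this path stays within distance $o(1)$ of $c_n(z)$ in $\Omega_n$.

Suppose that $f(z)=f(z')$. The map $(\zeta,\rho)\mapsto f(\zeta)+\rho\nu(\zeta)$ takes the same value at $(z,r/2)$ and $(z',r/2)$, and is a local diffeomorphism there. Hence there are $(z_n,\rho_n)\to(z',r/2)$ such that $E_n(z_n,\rho_n)$ and $E_n(z,r/2)$ have the same image in $\mathbb R^3$. Both points lie in $B_n(z)$, so they are equal. This contradicts the injectivity of $E_n$, and proves (3.2).

*Case 1: $q\neq0$.* Rotate the coordinate so that $q>0$. The coordinates $\int_0^z\sqrt{q_n/q}$ converge to $z$, and in them $h_n\to\log q$ locally uniformly. Passing to the limit in Lemma 2.5(ii) gives $0\ge2\beta\,\partial_x\log a-\beta^2$ off $\mathcal B$ for all $\beta$. So $\partial_xa=0$, and $U^2=q/a$ is independent of $x$.

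The real axis therefore misses $\mathcal B$. It is a unit speed line of curvature, with constant principal curvature $1+a$ and constant geodesic curvature. Along it $r$ and $f+r\nu$ are constant, and $f$ traverses a circle periodically. This contradicts (3.2).

*Case 2: $q=0$.* Now $r=1$ and we may assume $f+\nu=0$. By (3.2), $f$ is an injective conformal map of $\mathbb C$ into the unit sphere. It omits just one point, say the north pole. So $\Sigma_n$ contains discs $D_n$ converging smoothly to the cap $\{x_3\le\frac12\}$.

Let $K_n$ be the convex body bounded by $F_n(D_n)$ and lying below the plane $x_3=\frac14$. As in the proof of (3.2), the inward normal segments of length $\frac12$ from $D_n$ all end in one inscribed ball, of radius $1-o(1)$. These segments and this ball provide a lift of $K_n$ to $\Omega_n$.

We apply Alexandrov reflection. Let $s_0=o(1)$ be the lowest height at which $D_n$ has a vertical tangent plane. For $-\frac12\le s\le s_0$, let $K^s$ be the union of $K_n\cap\{x_3\le s\}$ and its mirror image in $\{x_3=s\}$. These convex bodies increase with $s$, and $K^{-1/2}\subset K_n$. The lift to $\Omega_n$ extends as $s$ increases, until the reflected cap touches $\Sigma_n$ at an interior point or $s$ reaches $s_0$. By the maximum principle in the first case, and the boundary point lemma in the second, the reflected cap lies in $\Sigma_n$. Then $\Sigma_n$ contains the closed surface $\partial K^s$, although it is connected and noncompact. $\square$

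### Collars

The complete conformal hyperbolic metric on $\Sigma$ has area $2\pi|\chi(\Sigma)|$. By the collar theorem [7], there are at most $3g-3+2k$ homotopically nontrivial conformal cylinders $[t_-,t_+]\times\mathbb S^1$ in $\Sigma$ with the following properties. The numbers $t_\pm$ are integers, except that $t_+=\infty$ at the punctures. The extensions $[t_--10,t_++10]\times\mathbb S^1$ are embedded and disjoint. Outside the cylinders, the hyperbolic injectivity radius has a universal positive lower bound.

We call these cylinders *collars*, and their complement the *thick part*. A *segment* is a subset $[n,n+1]\times\mathbb S^1$ of a collar, with $n\in\mathbb Z$. These choices depend only on the conformal structure.

**Proposition 3.3.** *There is a universal $\Lambda$ such that $P\le\Lambda$ on every segment, with at most $C(g+k)$ exceptions. The integral of $P$ over the thick part and the exceptional segments is at most $C(g+k)$.*

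*Proof.* By Proposition 3.1, the thick part has area at most $C(g+k)$, and $U\le C$ within distance $9$ of each collar.

*Step 1: narrow parts have bounded area.* Let $\ell(t)$ be the mean of $\log U$ on the circle at $t$. Then $\ell\le C$, and
$$
\ell''=\frac1{2\pi}\oint(W^2-U^2)\,d\theta\ \ge\ -\frac{\Theta}{2\pi}\ \ge\ -C,\qquad\text{where }\ \Theta(t)=\oint U^2d\theta. \tag{3.4}
$$
The function $C-\log U$ is nonnegative, with Laplacian at most $C$. By the weak Harnack inequality, there is a universal $c_1$ such that $U^2\le\frac18$ on every circle of a collar where $\ell\le-c_1$. Call $t\in[t_-,t_+]$ *wide* if $\ell(t)\ge-c_1$.

Since $\Theta=\oint|F_\theta|^2$, integration by parts and Wirtinger's inequality give
$$
\Theta''\ge2\oint|F_{\theta\theta}|^2-2\oint\langle F_{\theta\theta},\Delta F\rangle\ge\oint|F_{\theta\theta}|^2-\oint|\Delta F|^2\ge\Theta-4\oint U^4 .
$$
On an open interval with no wide points, $\Theta$ is thus bounded and satisfies $\Theta''\ge\Theta/2$. So the corresponding part of $\Sigma$ has area at most $C$.

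Let $I$ be the convex hull of the wide points of a collar; it may be empty. At a puncture $I$ is a half-line, because the end has infinite area.

*Step 2: integral bounds.* Near a wide point, $\ell$ is bounded above and $\ell''\ge-C$. Hence $|\ell|+|\ell'|\le C$ within distance $8$ of it. Between consecutive wide points $t_1<t_2$, Step 1 and (3.4) give
$$
\ell'(t_1)-C\le\ell'(t)\le\ell'(t_2)+C.
$$
So $|\ell'|\le C$ within distance $8$ of $I$. By (3.4), $\int P\le C$ on every subcylinder of unit length in that range.

Let $\Sigma'$ be the complement of all the cylinders $I\times\mathbb S^1$. It has area at most $C(g+k)$ by Step 1, and each of its boundary circles has total geodesic curvature $\pm2\pi\ell'$. Gauss–Bonnet now bounds $\int_{\Sigma'}(W^2-U^2)$, and gives
$$
\int_{\Sigma'}P\le C(g+k). \tag{3.5}
$$

We next show that
$$
\int|\log U-\ell|\le C\quad\text{on each unit subcylinder within distance }5\text{ of }I. \tag{3.6}
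$$
Let $t_1\le t_2$ be wide and put $J=[t_1-6,t_2+6]\times\mathbb S^1$. On functions with zero circle means, $\Delta$ is inverted by convolution with
$$
G=\frac1{2\pi}\log\big|1-e^{-|t|+i\theta}\big|,
$$
which is integrable and decays exponentially. So on $J$,
$$
\log U-\ell=G*\big(1_J\,\Delta(\log U-\ell)\big)+H
$$
with $H$ harmonic, and the first term has $L^1$ norm at most $C$ on each unit subcylinder. Within distance $6$ of $t_1$ or $t_2$, the function $\log U$ is bounded above and has bounded means, so it is bounded in $L^1$. Thus $|H|\le C$ on the circles at $t_1-5$ and $t_2+5$, and hence between them. This proves (3.6).

*Step 3: pointwise bounds.* By (3.5) and $\varepsilon$-regularity, $P\le C$ on all but $C(g+k)$ of the segments not contained in a cylinder $I\times\mathbb S^1$.

For a segment $T=[n,n+1]\times\mathbb S^1\subset I\times\mathbb S^1$, put $T^*=[n-2,n+3]\times\mathbb S^1$. We claim that there are universal $\varepsilon$ and $\Lambda$ such that $P\le\Lambda$ on $T$ whenever $T^*$ contains no umbilic and $\mathfrak m(T^*)\le\varepsilon$. By Lemma 2.5(iii) and the count of umbilics, these conditions fail for at most $C(g+k)$ segments. Together with Step 2, the claim therefore proves the proposition.

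If the claim fails, there are umbilic-free $T_j^*$ with $\mathfrak m_j(T_j^*)\to0$ and $\max_{T_j}P_j\to\infty$. Choose points $z_j$ within distance $1$ of $T_j$, and scales $\delta_j\to0$, so that in the coordinate $\zeta=(z-z_j)/\delta_j$ we have $P_j(0)=1$ and $P_j\le4$ on discs of radii tending to infinity. In this coordinate $U_j\le C\delta_j$, $W_j(0)\to1$ and $\Delta\log W_j=U_j^2-W_j^2$. By Harnack's inequality, a subsequence of $W_j$ converges locally uniformly to a positive function $W$ on $\mathbb C$. By Step 2, $\int_{\mathbb C}W^2<\infty$.

In the original coordinate, on the unit disc about $z_j$, subtract from $\log U_j$ the logarithmic potential of $W_j^2$. The remainder has bounded Laplacian. By (3.6) and the bound on $\ell'$, it is bounded in $L^1$ up to an additive constant. So its gradient is bounded near $z_j$. In the coordinate $\zeta$ this gives
$$
\log U_j(\zeta)=\text{const}_j+\frac1{2\pi}\int_{|\zeta'|<1/\delta_j}\log\frac{|\zeta-\zeta'|}{\max(1,|\zeta'|)}\,W_j^2(\zeta')+o(1),
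$$
locally uniformly. The integral is at most $C\log(1+|\zeta|)$, and is at least $-C$ at $\zeta=0$.

Since $|q_j|=U_jW_j$, a subsequence of $q_j/q_j(0)$ converges to an entire function of polynomial growth. It has no zeros, by Hurwitz's theorem, so it equals $1$. After a rotation, there are thus coordinates converging to $\zeta$ in which each $q_j$ is a positive constant.

Apply Lemma 2.5(ii) in these coordinates, with small $\beta$ of both signs. Since $\mathfrak m_j\to0$, we get $\partial_x\log\mu_j\to0$ as distributions. On the other hand,
$$
\Delta\log\mu_j=\mathfrak m_j-2(W_j^2-U_j^2)\longrightarrow-2W^2 .
$$
Therefore $\partial_xW^2=0$. This is impossible for a positive integrable function on $\mathbb C$. $\square$

### An Adapted Metric

Let $S\subset\overline\Sigma$ be a finite set containing the punctures, and let $A\ge1$ and $M\ge|S|$. A smooth conformal metric $\hat g$ on $\Sigma$ is *$(A,M)$-adapted to $S$* if there is a compact set $X\subset\Sigma$, the *core*, with the following properties.

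1. The Gauss curvature satisfies $|K|\le A$, and $\operatorname{Area}(X)\le AM$.
2. The closure of $\Sigma\setminus X$ consists of at most $AM$ *necks*. Each is isometric to $[0,l]\times\mathbb S^1$ with $l$ a positive integer, or to $[0,\infty)\times\mathbb S^1$.
3. At each boundary circle, a neck extends isometrically into $X$ by a cylinder of length $1$, called a *buffer*. The extended necks are disjoint and contain no point of $S$.

**Proposition 3.7.** *Let $P$ be the function in (2.1), or the sum of these functions for two CMC surfaces conformally parametrized by $\Sigma$. For every $S$ there is a metric $\hat g$ which is $(C,\,g+|S|)$-adapted to $S$ and satisfies $P|dz|^2\le C\hat g$.*

*Proof.* Put $M=g+|S|$. Proposition 3.3 holds for a sum of two functions as well, with the union of the two sets of exceptional segments and with $\Lambda$ doubled. We may assume $\Lambda\ge4$. Declare the segments meeting $S$ to be exceptional too.

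Remove from $\Sigma$ the interior of each maximal run of nonexceptional segments of length at least $20$. There are at most $CM$ such runs. What remains is a compact set $X_0$. Let $X_s$ be $X_0$ together with the parts of the runs within coordinate distance $s$ of it. Then $\int_{X_5}P\le CM$.

On $X_4$ solve, for a conformal metric $w|dz|^2$,
$$
\Delta\log w=2w-4P,\qquad w=\Lambda\ \text{ on }\partial X_4. \tag{3.8}
$$
The equation is independent of the coordinate. Its nonlinearity is increasing, so there is a unique smooth solution and the comparison principle holds.

The function $P$ is a sum of terms $P_i$ of the form $U^2$ or $W^2$, each satisfying $\Delta\log P_i\ge-2P$ away from its zeros. Thus
$$
\Delta\log P\ge P^{-1}\sum P_i\,\Delta\log P_i\ge-2P.
$$
So $P$ is a subsolution of (3.8), and $w\ge P$. The curvature $-1+2P/w$ of $w|dz|^2$ therefore lies in $[-1,1]$.

We claim that $\log w$ is bounded in $C^1$ on $X_3\setminus X_1$. By (2.4), $w\le C$ on $X_{7/2}\setminus X_{1/2}$. By Harnack's inequality, it then suffices to find a point with $w\ge\frac19$ on each circle of $\partial X_2$.

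Let $w_0|dz|^2$ be the complete hyperbolic metric of the interior of $X_5$. It is a subsolution of (3.8), and $w_0\le4$ on $\partial X_4$ by the Schwarz lemma. So $w\ge w_0$. Fix a boundary circle of $X_5$. The corresponding annular cover is conformally a cylinder $\{0<H<l\}$, with $H=0$ on that circle, and its hyperbolic metric gives $w_0\ge|\nabla H|^2/H^2$. The adjacent component of $X_5\setminus X_0$ lifts to this cover. On it $H$ is positive, harmonic and zero on the boundary circle, so its mean at distance $d$ from that circle is proportional to $d$. Hence $|\nabla H|\ge H/d$ somewhere at distance $d$. Taking $d=3$ proves the claim.

Integrating (3.8) and using Gauss–Bonnet, we get
$$
2\int_{X_2}w=4\int_{X_2}P-4\pi\chi(\Sigma)+\oint_{\partial X_2}\partial_n\log w\le CM .
$$
Finally, cut off $\log w$ to zero across $X_3\setminus X_2$, and use the metric $|dz|^2$ on the rest of the runs. The resulting metric $\hat g$, with core $X=X_5$, has all the stated properties. $\square$

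## IV. The Order Inequality

In this section we prove an estimate for Schrödinger operators in an adapted metric. All norms, integrals and derivatives, including $\Delta$, now refer to $\hat g$.

**Proposition 4.1.** *Let $\hat g$ be $(A,M)$-adapted to $S$. Let $u\not\equiv0$ be a smooth real solution of $\Delta u+Vu=0$, where $|V|\le A$, with $\operatorname{ord}_pu>-\infty$ at the punctures. Then*
$$
\sum_{p\in S}\operatorname{ord}_pu\le C(A)\,M .
$$

We shall construct a Carleman weight which is strongly subharmonic on the core. At each place on a neck it will either be strongly subharmonic, or have large gradient and half-integral mean slope. The total mass of its Laplacian, which determines the sum of its orders at $S$, will be at most $C(A)M$.

One identity is used twice. Let $J$ be rotation by $\pi/2$, and let $D$ be a metric connection on $T\Sigma$ with curvature function $K_D$, equal to $K$ for the Levi-Civita connection. For a vector field $Z$ and a smooth function $G$ with $G(0)=0$,
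$$
d\Big(\frac{G(|Z|^2)}{|Z|^2}\langle JZ,DZ\rangle\Big)=\Big(2G'(|Z|^2)\det DZ-K_D\,G(|Z|^2)\Big)\,d\text{vol}. \tag{4.2}
$$
This follows by writing $Z$ in polar form. We combine it with the algebraic identity
$$
(\operatorname{div}_DZ)^2+(\operatorname{curl}_DZ)^2=|DZ|^2+2\det DZ. \tag{4.3}
$$

### The Weight

Put $\tau=4+4(A+1)^2$. A constant $\Gamma\ge4\tau$, depending only on $A$, will be chosen below. Fix real numbers $\gamma_p$ for $p\in S$, a point $p_0\in S$, and a positive integer $R$.

Let $\Sigma_R$ be $\Sigma$ with its infinite necks truncated at $t=R$. Divide the necks of $\Sigma_R$ into unit segments $T$. For a vector $b=(b_T)$ with $0\le b_T\le\tau$, write $|b|=\sum b_T$. Let $\psi_b$ solve
$$
\Delta\psi_b=\tau1_X+\sum_Tb_T1_T\ \text{ on }\Sigma\setminus S,\qquad \psi_b=-\gamma_p(b)\log|\zeta|+O(1)\ \text{ at }p\in S.
$$
Here $\gamma_p(b)=\gamma_p$ for $p\ne p_0$, and $\gamma_{p_0}(b)$ is determined by the solvability condition on $\overline\Sigma$:
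$$
\sum_{p\in S}\gamma_p(b)=\frac{\tau}{2\pi}\operatorname{Area}(X)+|b|. \tag{4.4}
$$
Normalize $\psi_b$ to vanish at a fixed point of $X\setminus S$. It depends affinely on $b$, and on $\Sigma\setminus S$ it lies in $W^{2,m}_{\rm loc}$ for all finite $m$.

**Lemma 4.5.** *There is a vector $b$ with $|b|\le C(A)M$ such that on each segment $T$ of $\Sigma_R$, either $b_T=\tau$ or $|\nabla\psi_b|\ge\Gamma$ throughout $T$. The constant is independent of $R$ and of the $\gamma_p$.*

*Proof.* Choose a continuous $\omega:[0,\infty)\to[0,\tau]$, equal to $\tau$ on $[0,\Gamma]$ and to $0$ on $[2\Gamma,\infty)$. By Brouwer's theorem there is a $b$ with
$$
b_T=\omega\big(\min\nolimits_T|\nabla\psi_b|\big)\quad\text{for all }T.
$$
It satisfies the stated alternative, and it remains to bound $|b|$.

Put $\xi=\nabla\psi_b/\Gamma$, and apply (4.2) and (4.3) with $D=\nabla$ and $G(s)=s/(1+s)$. The boundary term at a puncture tends to $0$, since $\xi$ converges exponentially to a parallel field. At a point of $S\cap\Sigma$ it tends to $0$ or $\pm2\pi$. Hence
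$$
\int_\Sigma\frac{|\nabla\xi|^2}{(1+|\xi|^2)^2}\le\frac1{\Gamma^2}\int(\Delta\psi_b)^2+\int|K|+2\pi|S|\le C(A)M+\frac{2\pi\tau}{\Gamma^2}|b|. \tag{4.6}
$$

On a neck, let $s(t)$ be the mean of $\partial_t\psi_b$ over the circle at $t$. It is continuous, nondecreasing, and affine with slope $b_T$ on $T$. So in each neck, the segments on which $|s|\le4\Gamma$ somewhere contribute at most $8\Gamma+2\tau$ to $|b|$.

Any other segment $T=[n,n+1]\times\mathbb S^1$ with $b_T>0$ contains a point where $|\xi|\le2$ and a point where $|\xi|\ge4$. On $T^*=[n-1,n+2]\times\mathbb S^1$, the function $\Delta\psi_b$ depends only on $t$ and lies in $[0,\tau]$. Thus $\xi=\xi_0+e$, where
$$
e=\frac1\Gamma\Big(\int_n^t\Delta\psi_b\Big)\partial_t,\qquad |e|\le\frac{2\tau}\Gamma\le\frac12,\qquad|\nabla e|\le\frac\tau\Gamma,
$$
and $\xi_0$ is the gradient of a harmonic function.

Regard $\xi_0$ as an antiholomorphic map to the Riemann sphere. On $T$ it takes a value of modulus at most $\frac52$ and a value of modulus at least $\frac72$. By $\varepsilon$-regularity, its energy on $T^*$ is at least an absolute positive constant. Moreover
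$$
\frac{|\nabla\xi_0|^2}{(1+|\xi_0|^2)^2}\le\frac{8|\nabla\xi|^2}{(1+|\xi|^2)^2}+\frac{2\tau^2}{\Gamma^2}.
$$
So if $\Gamma/\tau$ is large, $T^*$ contributes at least an absolute constant $c>0$ to the left side of (4.6). The sets $T^*$ overlap with multiplicity at most three. Therefore
$$
|b|\le(8\Gamma+2\tau)AM+\frac{3\tau}{c}\Big(C(A)M+\frac{2\pi\tau}{\Gamma^2}|b|\Big).
$$
Fix $\Gamma$ so large that also $6\pi\tau^2\le c\,\Gamma^2/2$, and absorb the last term. $\square$

Fix this $b$, and call a segment *full* if $b_T=\tau$. We now adjust the mean slope $s$ on each neck.

Outside the full segments put $\sigma_0=\lfloor s-\frac12\rfloor+\frac12$. On a full segment, let $\sigma_0$ be the affine interpolation of the values of this expression at the two endpoints. Then $\sigma_0$ is nondecreasing and $s-1\le\sigma_0\le s$. On an infinite neck put $\sigma=\sigma_0$. On a finite neck put $\sigma=\sigma_0+1_{\{t>t_0\}}$, with $t_0$ chosen by continuity so that $\int(\sigma-s)\,dt=0$.

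Let $\eta(t)=\int_0^t(\sigma-s)$. Then $|\eta'|\le1$, $\eta$ vanishes on the boundary circles of the necks, and $\eta\le0$ on the infinite necks. Extend $\eta$ across each buffer by a cubic in $t$, and then by zero, so that the extension is $C^1$ at both edges of the buffer. On the buffers $|\eta''|\le4$.

Put $\psi=\psi_b+\eta$. On the necks, $\Delta\psi=\sigma'$ is a nonnegative measure and the mean of $\partial_t\psi$ is $\sigma$. Thus:

* on $X\setminus S$ and on full segments, $\Delta\psi\ge\tau-4$;
* on the other segments of $\Sigma_R$, we have $\Delta\psi\ge0$, $\ |\nabla\psi|\ge\Gamma-1$ and $\sigma\in\frac12+\mathbb Z$.

### The Carleman Estimate

**Lemma 4.7.** *For every smooth real $v$ with compact support in $\Sigma_R\setminus S$,*
$$
\|e^\psi(\Delta+V)v\|_{L^2}\ge\|e^\psi v\|_{L^2}.
$$

*Proof.* Let $D=\nabla-(*d\psi)\otimes J$ and $Z=e^\psi\nabla v$. Then
$$
K_D=K+\Delta\psi,\qquad \operatorname{div}_DZ=e^\psi\Delta v,\qquad \operatorname{curl}_DZ=0.
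$$
By (4.2) with $G(s)=s$, and (4.3),
$$
\int e^{2\psi}(\Delta v)^2=\int|DZ|^2+(K+\Delta\psi)|Z|^2 .
$$
This identity and the next are first obtained for smooth $\psi$. They extend by mollification to our $\psi$, which is locally Lipschitz with $\Delta\psi$ a measure.

On $X$ and on full segments, $K+\Delta\psi\ge1$. On the remaining circles, $K+\Delta\psi\ge0$ and $D_\theta$ is gauge equivalent to $\partial_\theta-\sigma J$. As $\sigma$ is half-integral, $\oint|D_\theta Z|^2\ge\frac14\oint|Z|^2$ there. Hence
$$
\int e^{2\psi}(\Delta v)^2\ge\frac14\int e^{2\psi}|\nabla v|^2 .
$$
Integration by parts gives
$$
\int e^{2\psi}|\nabla v|^2=\int|\nabla(e^\psi v)|^2+\big(|\nabla\psi|^2+\Delta\psi\big)e^{2\psi}v^2\ge(\tau-4)\int e^{2\psi}v^2 .
$$
So $\|e^\psi\Delta v\|\ge(A+1)\|e^\psi v\|$, and the lemma follows from $|V|\le A$. $\square$

*Proof of Proposition 4.1.* By Lemma 4.5, the right side of (4.4) is at most $C'M$, with $C'$ depending only on $A$. Suppose that
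$$
\sum_{p\in S}\operatorname{ord}_pu>(C'+2)M,
$$
where infinite orders are allowed. Choose real numbers $\gamma_p\le\operatorname{ord}_pu-2$ with $\sum\gamma_p\ge C'M$, and construct $\psi$ for each $R$. By (4.4), $\gamma_p(b)\le\gamma_p$ for every $p\in S$.

We need bounds for $\psi$ that are uniform in $R$; they may depend on everything else. On the infinite neck at a puncture $p$, let $\rho_p(t)$ solve $\rho_p''=\Delta\psi_b$ with $\rho_p(0)=\rho_p'(0)=0$. Extend it by zero to the rest of $\Sigma$. Then
$$
0\le\rho_p\le\rho_p'(\infty)\,t,\qquad \rho_p'(\infty)\le|b|\le C(A)M.
$$
The function $\psi_b-\sum\rho_p$ depends affinely on the numbers $\rho'_p(\infty)$ and on the $b_T$ of the finite necks. These form a bounded set of parameters, whose number is independent of $R$. On the neck at $p$, this function equals $(\gamma_p(b)-\rho_p'(\infty))\,t+O(1)$, uniformly in these parameters.

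Together with the properties of $\eta$, this shows that $\psi$ is bounded on each compact subset of $\Sigma\setminus S$, and that
$$
\psi\le\gamma_pt+O(1)\quad\text{on the neck at }p,
$$
both uniformly in $R$.

Apply Lemma 4.7 to $u$, cut off between $t=R-1$ and $t=R$ on the infinite necks, and between $|\zeta|=\varepsilon$ and $|\zeta|=2\varepsilon$ at the points of $S\cap\Sigma$. At such a point, interior estimates give
$$
|u|+|\zeta||\nabla u|=O\big(|\zeta|^{\gamma_p+3/2}\big),\qquad\text{while}\qquad e^\psi=O\big(|\zeta|^{-\gamma_p}\big).
$$
So for fixed $R$, the weighted cutoff error there is $O(\varepsilon^{1/2})$ in $L^2$, and we let $\varepsilon\to0$. On the infinite necks, $|u|+|\nabla u|=O(e^{-(\gamma_p+1)t})$. We conclude that
$$
\|e^\psi u\|_{L^2(\Sigma_{R-1})}=O(e^{-R}).
$$
Letting $R\to\infty$ gives $u\equiv0$, a contradiction. $\square$

## V. The Moduli Space

In this section we deduce the theorems stated in the introduction.

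*Proof of Theorem 1.5.* Let $\hat g=\hat w|dz|^2$ be the metric of Proposition 3.7. By (2.1), the Jacobi equation reads $\Delta_{\hat g}u+Vu=0$, with $0\le V=2P/\hat w\le C$. Apply Proposition 4.1 with $M=g+|S|$. $\square$

*Proof of Theorem 1.3.* Let $S$ consist of $p$ and the punctures, so that $g+|S|\le2(g+k)$. We first make an observation. Suppose that a real solution of $\Delta u+Vu=0$, with $V$ smooth, vanishes to exact finite order $m$ at $p$. Its leading Taylor term is then a nonzero harmonic polynomial $\operatorname{Re}(cz^m)$, so $\partial_z^mu(p)\ne0$. Hence
$$
j_Nu=0\quad\Longrightarrow\quad\operatorname{ord}_pu>N. \tag{5.1}
$$

(a) A nonzero $u\in\mathcal J(\Sigma)$ has nonnegative order at the punctures. So $\operatorname{ord}_pu\le2C_1(g+k)$ by Theorem 1.5. If $C_0\ge2C_1$, then $j_Nu\ne0$ by (5.1). The two dimension bounds now follow from Theorem 2.3.

(b) Let $\phi_y$ be the graph function near $p$ of the surface $\Sigma_y$ in Theorem 2.3. The map $y\mapsto j_N\phi_y$ is real analytic. Its differential at $0$ is the restriction of $j_N$ to $\mathcal J(\Sigma)$, which is injective by (a). After shrinking $Y$, it is therefore a real analytic embedding onto a closed submanifold of an open set in $\mathbb R^{2N+1}$. Restrict it to the zero set in Theorem 2.3.

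(c) The function $u=\log(U_1/U_2)$ is globally defined, and it is bounded by Theorem 2.2. Both $\log U_1$ and $\log U_2$ solve
$$
\Delta\omega=|q|^2e^{-2\omega}-e^{2\omega}
$$
in any holomorphic coordinate. Put $\omega_s=s\log U_1+(1-s)\log U_2$. Subtracting the two equations gives $\Delta u+Vu=0$, where
$$
0\le V=2\int_0^1\big(e^{2\omega_s}+|q|^2e^{-2\omega_s}\big)\,ds\le P_1+P_2
$$
by convexity. Apply Proposition 3.7 to $P_1+P_2$, and then Proposition 4.1. Either $u\equiv0$, or $\operatorname{ord}_pu\le C(g+k)$ with $C$ universal. If $C_0\ge C$, the second possibility is excluded by (5.1). So the two surfaces have the same metric, mean curvature and Hopf differential. They are congruent by Bonnet's theorem. $\square$

**Remark 5.2.** The argument for (a) also applies to growing fields. The Jacobi fields which are $O(e^{\gamma_jt})$ on the $j$-th end, where $\gamma_j\ge0$, form a space of dimension at most $2\sum_j\gamma_j+C(g+k)$. Finite dimensionality of such spaces for general bounded potentials was proved in [8].
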